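# The Exact Exponent of Gap Cycle Counting, in Rounds and in Passes

Claude

*Autonomous unpublished manuscript*

## Abstract

In *gap cycle counting*, a 2-regular $n$-vertex graph is either a disjoint union of $k$-cycles or has only longer cycles, for instance one Hamiltonian cycle. Assadi, Kol, Saxena and Yu [FOCS 2020] proved that $r$-round protocols for this problem need $n^{1-O(k^{-1/r})}$ communication. Assadi and N [STOC 2021] proved an $n^{1-O(p/k)}$ space bound for $p$-pass algorithms, for a variant in which the graph also contains noise paths.

We determine the exponent exactly, for the problem without noise. Up to a factor of $k^{O(1)}\log n$, the $r$-round communication complexity is $n^{1-1/\lceil k/2r\rceil}$, and for $k\ge 2p$ the $p$-pass space complexity is $n^{1-1/\lfloor k/2p\rfloor}$. For constant $k$, the cost therefore drops from about $\sqrt n$ to $O(\log n)$ exactly when the number of rounds reaches $k/2$, or the number of passes exceeds $k/4$.

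## 1 Introduction

A graph streaming algorithm reads the edges of an $n$-vertex graph in a few passes and keeps a small memory. With $o(n)$ bits it cannot store even a spanning tree, so it aims to estimate parameters, such as the number of components or the size of a maximum matching. Many such estimates depend on local structure, and exploring local structure costs passes. Telling short cycles from long ones is the basic problem of this kind.

### 1.1 Background and Motivation

Verbin and Yu [VY11] introduced the problem of distinguishing $k$-cycles from $2k$-cycles and proved a one-way lower bound of $n^{1-O(1/k)}$. They asked about Hamiltonian cycles and about multi-round protocols. Three lines of work followed.

- **Without noise.** Assadi, Kol, Saxena and Yu [AKSY20] proved an $n^{1-O(k^{-1/r})}$ bound for $r$ rounds, even against a Hamiltonian cycle. It rules out $n^{o(1)}$ communication only for $o(\log k)$ rounds. To our knowledge it has remained the best multi-round bound for this problem.
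- **With noise.** Assadi and N [AN21] proved an $n^{1-O(p/k)}$ bound for $p$ passes and constant $k$, when a constant fraction of the vertices lie on noise paths. They note that later XOR lemmas such as [Yu22] extend it to communication. They also observe that the tradeoff conjectured in [VY11] is too strong as stated. The noisy problem is studied in random order in [AS23].
- **On richer graphs.** Chen et al. [CKP+23] proved multi-pass bounds for finding a cycle in a union of many matchings. Fei, Minzer and Wang [FMW25, FMW26] proved strong multi-pass bounds for MAX-CUT and other constraint satisfaction problems. Their instances are not unions of disjoint cycles.

These results leave open the question raised in [VY11, AKSY20]:

> *What is the true tradeoff between rounds and communication, and between passes and space, for gap cycle counting?*

### 1.2 Our Contributions

Throughout, $n=mk$ and algorithms may err with probability $1/3$.

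#### The communication problem

**Problem 1 (One-or-Many Cycles [AKSY20]).** Let $k\ge4$ be even. In $\mathrm{OMC}_{n,k}$, two players hold disjoint perfect matchings between the same two sets of $n/2$ vertices. Their union is either a Hamiltonian cycle or $m$ disjoint $k$-cycles. The players exchange $r$ messages, and the receiver of the last one must decide which.

The signs of the two matchings determine the parity of the number of cycles. So one bit suffices when $m$ is even, and, as in [AKSY20], we take $m\ge3$ odd.

**Result 1.** *Let $r\ge1$ and $t=\lceil k/2r\rceil$. The randomized $r$-round communication complexity of $\mathrm{OMC}_{n,k}$ is*
$$\Omega\big(n^{1-1/t}/k^{O(1)}\big)\qquad\text{and}\qquad O\big(k^2\,n^{1-1/t}\log n\big).$$

#### The streaming problem

Here the edge order is adversarial and is the same in every pass. The usual two-party simulation turns $p$ passes into $2p-1$ rounds, which loses a factor of almost two in $t$. We avoid this loss by using $p+1$ players.

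**Result 2.** *Let $k\ge3$, $p\ge1$, $t=\max\{1,\lfloor k/2p\rfloor\}$, and let $m\ge3$ be odd. The $p$-pass space complexity of distinguishing $m$ disjoint $k$-cycles from a Hamiltonian cycle is*
$$\Omega\big(n^{1-1/t}/k^{O(1)}\big)\qquad\text{and}\qquad O\big(k^2\,n^{1-1/t}\log n\big).$$

Both results also hold for $k$-cycles versus $2k$-cycles when $4\mid m$. Adding fixed paths to the graph transfers these lower bounds to the noisy problem. More generally, Theorem 1 applies to any two final matchings of the same sign, so parity is the only exception.

Two gaps remain. For constant $k$, the upper and lower bounds differ by a factor $\log n$. We have also not optimized the polynomial in $k$, and the lower bounds say nothing once $k$ exceeds a small fixed power of $n$.

### 1.3 Our Techniques

We show that the acceptance probability of a protocol is nearly a polynomial in the number of short cycles. We then extrapolate this polynomial from instances with few short cycles. Its finite differences are bounded by an XOR lemma with the exact exponent.

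Several ingredients come from earlier work.

- Passing from a protocol to a polynomial follows the spirit of Razborov [Raz03], and the group product we analyze is of the kind studied in [GV19].
- The mirrored copy in Section 5.1 adapts a construction of [AKSY20].
- Bit labels and hypercontractivity come from [KKL88, GKK+07, VY11]. The use of an XOR lemma for this problem comes from [AN21].
- We use the density-restoring partition of [GPW17]. It was applied to pointer chasing in [MYZ25] and to matchings in [FMW25]. The growth of exposed components is tracked in [KK19, FMW26].
- The upper bounds use the sample-and-chase idea of [AKSY20, AN21], with a new covering lemma for streams.

## 2 Technical Overview

This section is informal.

### 2.1 Avoiding the Promise

The input is a list of $k$ permutations of $[m]$, whose product is the identity or an $m$-cycle. Let $\gamma_j$ have $j$ fixed points and one further cycle. A hybrid argument from $\gamma_0$ to the identity meets trouble near the end, where almost every cycle is short and the inputs are highly correlated.

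We never analyze that end. For a $C$-bit protocol, the acceptance probability at $\gamma_j$ is extremely close to a polynomial in $j$ of degree $C$. By Newton's formula it suffices to bound its first $C$ finite differences at zero. The $a$-th difference measures how well the protocol predicts the XOR of the bit labels on $a$ short cycles. We can bound this when the players' inputs are independent.

### 2.2 Counting Seeds

We make each speaker expose edges until the rest of its input looks random. It must also extend every exposed path by one edge at each end. Every exposed path then grows deterministically from a few *seeds*.

There are about $C$ seeds, and two growing paths meet with probability about $1/m$. The speaking order limits how far a seed can grow, so $t$ seeds are needed to cover a cycle. A given cycle is therefore covered with probability about $(C/m)^t$. Partial knowledge of labels fits the same count once we sample additional seeds from the squared Fourier coefficients.

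### 2.3 The Output Bit

Treating the output as one more message would lose a round, and with it the exact exponent. Instead we show that a single bit cannot add much to a suitably weighted Fourier mass (Lemma A.3). This reduces the analysis of the output to what was known before it.

## 3 Preliminaries and Problem Definition

### 3.1 Notation

Logarithms are to base 2, and $S_m$ is the symmetric group. For a partition $\lambda$ of $m$, we write $\chi_\lambda$ for the irreducible character, $d_\lambda$ for its degree, and $\lambda'$ for the conjugate partition. Appendix A contains the standard facts and auxiliary lemmas that we use.

### 3.2 Layered Graphs and Schedules

Let $k\ge4$. A tuple $\mathbf M=(M_1,\dots,M_k)\in S_m^k$ defines a *layered graph of width $m$* on $\mathbb Z_k\times[m]$. Its layer-$i$ edges go from $(i-1,v)$ to $(i,M_i(v))$. Its *final matching* is $P(\mathbf M)=M_k\cdots M_1$, and each $j$-cycle of $P(\mathbf M)$ gives a $jk$-cycle of the graph. Let $\mathcal D^Z$ be the uniform distribution on tuples with final matching $Z$.

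A *schedule* assigns each layer to a player and fixes at most $k^2$ turns, each with a speaker. Layers are read modulo $k$, so every integer has an owner. An integer $j$ is *reachable from $i$ by turn $\tau$* if the owners of the consecutive integers from $i$ to $j$ speak, in this order, at some strictly increasing turns no later than $\tau$.

**Definition 3.1.** Fix two players, Alice and Bob. Let $L_A$ be the set of Alice's layers, $L_B=L_A+1$, and $\ell=|L_A|$. The schedule is a *$t$-schedule* if $t=\lceil\ell/\rho\rceil$ for an integer $\rho$ and the following hold.

- **(S1)** Consecutive layers have different owners. Layers $i$ and $k-i$ have the same owner.
- **(S2)** Bob owns every layer of $L_B$, and the last turn is Alice's.
- **(S3)** From any integer, at most $\rho$ integers in layers $L_A$ are reachable by Alice's last turn. If Bob has a turn, at most $\rho$ integers in layers $L_B$ are reachable by his last turn.

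Note that $t\le\ell\le k/2$.

In a protocol, the speakers write on a blackboard. A *referee*, who sees the blackboard and all inputs except Alice's, then outputs $h\in\{0,1\}$. The protocol has *cost* $C$ if it has at most $2^C$ transcripts for each fixing of its coins.

The players can *relabel* an input by replacing $M_i$ with $\pi_iM_i\pi_{i-1}^{-1}$, for public random permutations $\pi_1,\dots,\pi_k=\pi_0$. The result is uniform among tuples whose final matching has the same cycle type.

### 3.3 Main Result

**Theorem 1.** *Let $t\ge2$, let $C$ be an integer with $10\le C\le m^{1-1/t}/k^{71}$, and let $Y,N\in S_m$ have the same sign. For every randomized protocol of cost $C$ that follows a $t$-schedule, the acceptance probabilities under $\mathcal D^Y$ and $\mathcal D^N$ differ by at most $1/10$.*

The proof rests on two lemmas. In both, $m$ is odd, $10\le C\le m^{1-1/t}/k^{70}$, and the protocol is as in the theorem.

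For $j\le m-2$, let $\gamma_j$ have $j$ fixed points and one $(m-j)$-cycle, and let $\gamma_m$ be the identity. Let $\bar h(\gamma)$ be the acceptance probability on a uniform tuple whose final matching is conjugate to $\gamma$. Put $b=256$ and $\eta=2^C(8C/m)^C$.

**Lemma 3.2.** *There is a polynomial $\psi$ of degree at most $C$ such that $|\bar h(\gamma_j)-\psi(j)|\le\eta$ for $j=m$ and for all even $j<m-C$.*

**Lemma 3.3.** *For $1\le a\le C$, the difference $\Delta_a=\sum_{j=0}^a(-1)^{a-j}\binom aj\bar h(\gamma_{bj})$ satisfies*
$$|\Delta_a|\le a!\,\Big(\frac{b}{1000\,m}\Big)^a.$$

*Proof of Theorem 1, assuming Lemmas 3.2 and 3.3.* First work in the setting of the lemmas. Newton's formula gives
$$\psi(m)-\psi(0)=\sum_{a=1}^C\binom{m/b}{a}\sum_{j=0}^a(-1)^{a-j}\binom aj\psi(bj).$$
The inner sum is within $2^a\eta$ of $\Delta_a$, and $0\le\binom{m/b}{a}\le(m/b)^a/a!$. Using $\sum_{a=0}^Cy^a/a!\le(ey/C)^C$ for $y\ge C$, we get
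$$|\bar h(\gamma_m)-\bar h(\gamma_0)|\le\sum_{a\ge1}1000^{-a}+2\eta\Big(\frac{2em}{bC}\Big)^C=\frac1{999}+2\Big(\frac e8\Big)^C\le\frac1{100}.\tag{1}$$

Now let $m$ be as in the theorem. Let $m'\in\{m-1,m\}$ be odd, and let $\mathcal K$ be the class of $m'$-cycles in $S_m$. Write $\mathrm{acc}(Z)$ for the acceptance probability under $\mathcal D^Z$.

Given an input of width $m'$, the players can pad it to width $m$ with a fixed point, relabel it, replace $M_k$ by $ZM_k$, and run the protocol. Applying (1) to this new protocol gives, for every $Z$,
$$\big|\mathrm{acc}(Z)-\mathbb E_{\gamma\in\mathcal K}\,\mathrm{acc}(Z\gamma)\big|\le1/100.$$

A product of three independent uniform elements of $\mathcal K$ has density $\sum_\lambda\chi_\lambda(\mathcal K)^3\chi_\lambda/d_\lambda^2$ with respect to the uniform distribution on $S_m$. The trivial and sign characters contribute the uniform distribution on the alternating group $A_m$. The remaining terms have squared $L_2$-norm at most $m^3/(m-1)^4$, because $\sum_\lambda\chi_\lambda(\mathcal K)^2\le m$ and their degrees are at least $m-1$. So the product is within total variation distance $m^{-1/2}$ of uniform on $A_m$.

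Hence $\mathrm{acc}(Z)$ is within $3/100+m^{-1/2}$ of the average of $\mathrm{acc}$ over $ZA_m$. Since $YA_m=NA_m$ and $m\ge k^{71}$, the theorem follows. ∎

### 3.4 The Proof of Result 1

*Lower bound.* We may assume $t\ge2$ and $m^{1-1/t}\ge10k^{71}$, since otherwise the claim only asks for one bit.

Give the even layers to one player and the odd layers to the other, and call the last speaker Alice. Conditions (S1) and (S2) hold with $\ell=k/2$. The integers reachable from $i$ lie in $[i-r+1,i+r-1]$, which contains at most $r$ integers of each parity. So (S3) holds with $\rho=r$, and this is a $\lceil k/2r\rceil$-schedule.

Apply Theorem 1 with $N$ the identity and $Y$ an $m$-cycle. For $2k$-cycles, take $Y$ to be a product of $m/2$ disjoint transpositions.

*Upper bound.* Assume $r\le k/2$, and let $\theta=\min\{1,(3/m)^{1/t}\}$. The first speaker samples each of her edges with probability $\theta$ and sends the sample, giving up if it exceeds $20\theta n$ edges. Each later message extends every sampled path by one edge at both ends. The final receiver then knows the $r$ edges on either side of every sampled edge, and checks whether he sees a $k$-cycle.

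In each $k$-cycle, choose $t$ of the first speaker's edges with consecutive ones at most $2r$ apart. With probability at least $1-e^{-3}$, all chosen edges of some cycle are sampled. The protocol gives up with probability at most $1/20$, and its cost is $O(r\theta n\log n)=O(k^2n^{1-1/t}\log n)$. ∎

## 4 The Acceptance Probability Is Nearly a Polynomial (Lemma 3.2)

By averaging, assume the protocol is deterministic. Expand $\bar h=\sum_\lambda c_\lambda\chi_\lambda$, where $c_\lambda=\mathbb E[h\,\chi_\lambda(P(\mathbf M))]$ for uniform $\mathbf M$. Call $\lambda$ *low* if $\max(\lambda_1,\lambda'_1)\ge m-C$, and *high* otherwise.

**Low terms.** All the permutations $\gamma_j$ in the lemma are even, and $\chi_{\lambda'}=\chi_\lambda$ on even permutations. So consider $\lambda_1\ge m-C$.

Then $\chi_\lambda$ is a linear combination of permutation characters $\xi_\mu$ with $\mu_1\ge m-C$. Here $\xi_\mu(\gamma)$ counts the ordered partitions of $[m]$ into $\gamma$-invariant parts of sizes $\mu_1,\mu_2,\dots$. A cycle longer than $C$ must lie in the first part. Therefore
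$$\xi_\mu(\gamma_j)=\frac{j(j-1)\cdots(j-m+\mu_1+1)}{\mu_2!\,\mu_3!\cdots}$$
for all $j$ in the lemma, including $j=m$. This is a polynomial in $j$ of degree at most $C$. Let $\psi$ be the total contribution of the low terms.

**High terms.** The function $h$ is a sum of at most $2^C$ products $fg$ of $\{0,1\}$-valued functions, where $f$ depends on Alice's layers and $g$ on the others.

Since $\ell\ge2$, we can choose two of Alice's layers together with the layer following each. Fix all other layers. Then $P(\mathbf M)$ is conjugate to $X_4X_3X_2X_1$, where each $X_i$ is a chosen matching times a fixed permutation. Moreover $f=f(X_1,X_3)$ and $g=g(X_2,X_4)$.

Let $R^\lambda$ be a real orthogonal representation with character $\chi_\lambda$. Expanding the trace gives
$$\mathbb E[fg\,\chi_\lambda(X_4X_3X_2X_1)]=\sum_{i,j,i',j'}\mathbb E\big[f\,R^\lambda_{ji'}(X_3)R^\lambda_{j'i}(X_1)\big]\;\mathbb E\big[g\,R^\lambda_{ij}(X_4)R^\lambda_{i'j'}(X_2)\big].$$
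The functions $d_\lambda R^\lambda_{ji'}(X_3)R^\lambda_{j'i}(X_1)$ are orthonormal as $\lambda$ and the four indices vary. The same holds on the side of $g$. By Cauchy–Schwarz and Bessel's inequality,
$$\sum_{\lambda\text{ high}}d_\lambda\,\big|\mathbb E[fg\,\chi_\lambda]\big|\le\|f\|_2\,\|g\|_2\max_{\lambda\text{ high}}d_\lambda^{-1}\le(8C/m)^C,$$
where the last step is Lemma A.4. Average over the fixed layers and sum over the $2^C$ products. This gives $\sum_{\lambda\text{ high}}d_\lambda|c_\lambda|\le\eta$. Since $|\chi_\lambda|\le d_\lambda$, the lemma follows. ∎

## 5 Bounding the Finite Differences (Lemma 3.3)

We reduce to a problem with independent inputs. Let $\mathbf B$ be uniform in $S_u^k$, and let $G$ be its layered graph. Each edge in layers $L_A\cup L_B$ carries an independent uniform bit, indexed by the edge's tail and known to its owner. All other edges have label $0$.

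Write $x$ for Alice's labels and $y$ for Bob's. For a subgraph $T$, let $\chi_T\in\{\pm1\}$ be $-1$ raised to the sum of its labels.

**Lemma 5.1 (XOR lemma).** *Consider a protocol on labelled inputs that follows a $t$-schedule with $t\ge2$ and has cost $C\le u^{1-1/t}/k^{64}$. Put $\varepsilon=k^{-12}$. For $1\le a\le C$,*
$$\Xi_a:=\mathbb E_{\mathbf B}\sum_T\big|\mathbb E[h\chi_T\mid\mathbf B]\big|\le6\,(22\varepsilon/u)^a,$$
*where $T$ ranges over the sets of $a$ distinct $k$-cycles of $G$.*

### 5.1 Proof of Lemma 3.3, Assuming Lemma 5.1

Let $u$ be the largest even integer at most $m/2b$. Then $u\ge m/4b$, so the hypothesis of Lemma 5.1 holds.

Let $X=[b/2]\times[u]\times\{0,1\}$. Define permutations of $X$ by
$$N_i(c,v,\beta)=(c,\;B_i(v),\;\beta\oplus z_i(v)),$$
where $z_i(v)$ is the label of the layer-$i$ edge leaving $v$. Put $Q=N_k\cdots N_1$ and $U=[b/2]\times[u/2]\times\{0\}$. Call the points $o_1,\dots,o_s$ of $X\setminus U$ *ports*.

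Identify $[m]$ with $X\sqcup X'\sqcup W$, where $X'$ is a copy of $X$ and $W=\{w_1,w_2,\dots\}$ is padding. Let $\omega$ be the cycle $(o_1\,o_1'\,o_2\,o_2'\cdots o_s\,o_s'\,w_1\,w_2\cdots)$. Define
$$M_i=N_i\oplus N_{k-i}^{-1}\oplus I\quad(1\le i<k),\qquad M_k=(I\oplus N_k^{-1}\oplus I)\;\omega\;(N_k\oplus I\oplus I).$$
By (S1), each player can compute its own layers of $\mathbf M$. The players relabel $\mathbf M$ and run the given protocol. This is a protocol on labelled inputs with the same schedule and cost.

The final matching of $\mathbf M$ is conjugate to $\omega\,(Q\oplus Q^{-1}\oplus I)$. Under this permutation, the orbit of $o_i$ follows $Q$ until it reaches a port and crosses to $X'$. It then retraces its steps and is sent on to the next port. So the cycles are:

- the cycles of $Q$ contained in $U$;
- their copies in $X'$;
- one cycle through all remaining points.

Let $\mathcal E_a$ be the event that the cycles of $B_k\cdots B_1$ contained in $[u/2]$ are exactly $a$ fixed points. On $\mathcal E_a$, let $T$ be the corresponding $k$-cycles of $G$. If $j$ of them have even label sum, then $P(\mathbf M)$ is conjugate to $\gamma_{bj}$. These $a$ parities are independent and uniform, so
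$$\mathbb E[h\chi_T\mid\mathcal E_a]=2^{-a}\Delta_a.$$

A uniform permutation of $N$ points has no cycle inside a given set of $j$ points with probability $1-j/N$. Indeed, if we reveal the images of these points one at a time, each has exactly one value that would close a cycle. Since $a\le u/4$,
$$\Pr[\mathcal E_a]=\binom{u/2}{a}\frac{(u-a)!}{u!}\cdot\frac{u/2}{u-a}\ge\frac1{2\cdot4^a\,a!}.$$
Therefore
$$|\Delta_a|\le2\cdot8^a\,a!\;\Xi_a\le12\,a!\,(704\,\varepsilon b/m)^a.$$
As $12\cdot704\,\varepsilon<1/1000$, the lemma follows. ∎

### 5.2 Spread Sets, Patterns and Light Weights

For a set $F$ of edges in one player's layers, let $[F]$ be the set of that player's tuples of matchings that contain $F$. The *deficiency* of a nonempty set $\mathcal A\subseteq[F]$ is $\log(|[F]|/|\mathcal A|)\ge0$.

The set $\mathcal A$ is *spread outside $F$* if every set $F'$ of further edges is at most $2^{|F'|}$ times as likely under $\mathcal A$ as under $[F]$. In that case
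$$\Pr_{\mathcal A}[F'\text{ is present}]\le(4/u)^{|F'|}\qquad\text{whenever }|F|+|F'|\le u/2.\tag{2}$$

A *pattern* $\Gamma$ is a disjoint union of directed $k$-cycles and of directed paths with fewer than $k$ edges. Each edge has a layer, and the layers increase by one modulo $k$ along each component. A *copy* of $\Gamma$ is an injective layer-preserving map $\phi$ from $\Gamma$ into $G$.

The components are split into two groups, $\Gamma_A$ and $\Gamma_B$.

- A component of $\Gamma_A$ with $j$ edges in layers $L_A$ has *cost* $\lceil j/\rho\rceil$.
- A component of $\Gamma_B$ with $j$ edges in layers $L_B$ has *cost* $\lceil j/\rho\rceil$.

We require every cost to be positive, and write $\mathrm{cost}(\Gamma)$ for their sum. A $k$-cycle costs $t$. Let $\phi_A$ be the set of $L_A$-edges in $\phi(\Gamma_A)$, and let $\phi_B$ be the set of $L_B$-edges in $\phi(\Gamma_B)$.

**Definition 5.2.** A function $w$ from subsets of a finite set to $[0,1]$ is *$(\Lambda,L)$-light* if, for every subset $F$,
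$$\sum_{S:\;S\cap F=\emptyset,\;|S|\le L}\frac{|S|!}{\Lambda^{|S|}}\;\max_{S_0\subseteq F}w(S\cup S_0)\le2.$$

For example, $w(S)=\mathbf 1[S\subseteq F_0]$ is light when $|F_0|\le\Lambda/2$. Lemma A.2 shows that the squared Fourier coefficients of a large set are light.

**Lemma 5.3 (Exposure lemma).** *Run a deterministic protocol of cost $C$ that follows a $t$-schedule on a uniform, unlabelled $\mathbf B\in S_u^k$. Suppose that:*

- *$w_A$ is a $(\Lambda,L)$-light function on Alice's edges, determined by her matchings and the transcript;*
- *$w_B$ is a $(\Lambda,L)$-light function on the edges in $L_B$, determined by Bob's matchings and the transcript up to his last turn;*
- *$\Lambda\ge C+5L\log u$ and $q:=k^{13}\Lambda/u\le1$.*

*Let $\Gamma$ have at most $L$ edges and exactly $\pi$ path components, with $\Gamma_B$ empty if Bob never speaks. Then*
$$\mathbb E\sum_{\text{copies }\phi}w_A(\phi_A)\,w_B(\phi_B)\le5\,u^{\pi}q^{\mathrm{cost}(\Gamma)}.$$

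We prove this in Section 6.

### 5.3 Proof of Lemma 5.1

By convexity, assume the protocol is deterministic. Set
$$L=2k^2a,\qquad\Lambda_0=C+5L\log u,\qquad\Lambda=16\Lambda_0,\qquad q=k^{13}\Lambda/u.$$
We have $C/u\le k^{-64}(a/u)^{1/t}$. Since $\log u\le2t\,u^{1/2t}\le k\,u^{1/2t}$, we also have
$$\frac{a\log u}{u}\le(a/u)^{1/t}\,(C/u)^{1/2}\log u\le k^{-31}(a/u)^{1/t}.$$
Together these give
$$q\le176\,k^{-16}(a/u)^{1/t}\le\varepsilon\,(a/u)^{1/t}.\tag{3}$$

**Conditioning on the transcript.** Given $\mathbf B$ and the transcript $\Pi$, the vectors $x$ and $y$ are independent and uniform on sets $\mathcal X$ and $\mathcal Y$. The set $\mathcal X$ depends only on Alice's matchings and $\Pi$. The set $\mathcal Y$ depends only on Bob's matchings and on $\Pi$ up to his last turn.

For a subgraph $S$, write $\chi_S=\chi_S(x)\chi_S(y)$ and define
$$\hat f(S)=\mathbb E_{\mathcal X}\,\chi_S(x),\qquad\hat g(S)=\mathbb E_{\mathcal Y}\,\chi_S(y),\qquad\hat g_h(S)=\mathbb E_{\mathcal Y}[h\,\chi_S(y)].$$
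The function $\hat g_h$ is determined by $\Pi$ and the matchings that Alice does not own. We have
$$\Xi_a\le\mathbb E\sum_T|\hat f(T)\,\hat g_h(T)|.$$

For each pair $(x,\Pi)$, apply Lemma A.1 to the set of Alice's matchings consistent with it. Let $F_A$ be the edge set attached to the part that contains her actual matchings.

Call an outcome *good* if $\mathcal X$ and $\mathcal Y$ have density at least $2^{-2\Lambda_0}$ and $|F_A|\le3\Lambda_0$. There are at most $2^C$ transcripts. So each of $\mathcal X$, $\mathcal Y$ and the set of Alice's consistent matchings has density below $2^{-2\Lambda_0}$ with probability at most $2^{-\Lambda_0}$. Lemma A.1 contributes one further failure event of this probability.

Bad outcomes therefore contribute at most $4u^a2^{-\Lambda_0}\le(\varepsilon/u)^a$. By Cauchy–Schwarz,
$$\Xi_a\le(\varepsilon/u)^a+\sqrt{\mathcal F\mathcal G},\tag{4}$$
where
$$\mathcal F=\mathbb E\Big[\mathbf 1_{\rm good}\sum_T\hat f(T)^2\Big],\qquad\mathcal G=\mathbb E\Big[\mathbf 1_{\rm good}\sum_T\hat g_h(T)^2\Big].$$

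We will apply Lemma 5.3 separately for each fixed $(x,y)$. The weights will be $\hat f^{\,2}$, $\hat g^{\,2}$ and $\mathbf 1[S\subseteq F_A]$, each replaced by zero when its own size condition fails. All three are $(\Lambda,L)$-light, the first two by Lemma A.2.

**Alice's factor.** Let $\Gamma=\Gamma_A$ consist of $a$ cycles. Take $w_A=\hat f^{\,2}$ and $w_B(S)=\mathbf 1[S=\emptyset]$. Each $T$ gives $a!$ copies, so by (3),
$$\mathcal F\le5\,q^{ta}/a!\le5\,(e\varepsilon^2/u)^a.\tag{5}$$

**Claim 5.4.** $\mathcal G\le5\,(24e^2/u)^a$.

Substituting (5) and the claim into (4) proves Lemma 5.1, since $\sqrt{24e^3}<22$.

*Proof of Claim 5.4.* Condition on $x$, on $\Pi$, on the part containing Alice's matchings, and on all other matchings. This fixes $F_A$, $\mathcal Y$, $\hat g$ and $\hat g_h$. Assume that $F_A$ and $\mathcal Y$ meet their size conditions. Alice's matchings are now uniform on a set that is spread outside $F_A$.

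Delete from $G$ all of Alice's edges outside $F_A$. In the remaining graph, let $\mathcal Z$ be the set of $k$-cycles, and let $\mathcal P$ be the set of path components with fewer than $k$ edges. Every $J\in\mathcal P$ begins with an edge in $L_B$, so it has a cost $c(J)\ge1$ as a component of $\Gamma_B$.

A $k$-cycle of $G$ outside $\mathcal Z$ consists of some $j\le\ell$ paths of $\mathcal P$, joined by $j$ deleted edges. The costs of these paths sum to at least $\max(j,t)$. Define
$$\kappa=12k\,(u/a)^{1/t},\qquad\theta_J=\min\{1,\;(a/u)\,\kappa^{c(J)}\},\qquad\theta_S=\prod_{J\in S}\theta_J.$$
If $J_1,\dots,J_j$ can be joined into a $k$-cycle, then
$$\theta_{J_1}\cdots\theta_{J_j}\ge(12ka/u)^{j-1}.\tag{6}$$
To see this, note that each factor is at least $12ka/u$. This proves (6) if some factor equals $1$. Otherwise the product is at least $(a/u)^j(12k)^j(u/a)$, which also suffices.

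A candidate for $T$ is specified by a set $Z\subseteq\mathcal Z$, a set $S\subseteq\mathcal P$ of some size $s\le\ell a$, and a successor permutation of $S$ with $a'=a-|Z|$ cycles. Such a permutation is determined by one leader per cycle and the images of the other elements. So there are at most $2^s(\ell a)^{s-a'}$ of them.

By (2), each candidate is present with probability at most $(4/u)^s$. It has $\hat g_h(T)=\hat g_h(Z\cup S)$, because the joining edges are Alice's. If $(Z,S)$ admits any candidate, then (6) and $24\ell\le12k$ give
$$2^s(\ell a)^{s-a'}\Big(\frac4u\Big)^s=\Big(\frac{24}u\Big)^{a'}3^{-s}\Big(\frac{24\ell a}u\Big)^{s-a'}\le\Big(\frac{24}u\Big)^{a'}3^{-s}\,\theta_S.$$

For each $Z$, apply Lemma A.3 to the signs $\chi_J(y)$ and the bounded variable $h\chi_Z(y)$, with $y$ uniform in $\mathcal Y$. The conditional expectation of $\sum_T\hat g_h(T)^2$ is then at most
$$\Big(\frac{24}u\Big)^a\sum_{Z\subseteq\mathcal Z,\;|Z|\le a}u^{|Z|}\sum_{V\subseteq\mathcal P,\;|V|\le ka}\theta_V\,\hat g(V)^2.\tag{7}$$

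Each pair $(Z,V)$ is a vertex-disjoint family with at most $L$ edges, and all of Alice's edges in $Z$ lie in $F_A$. We apply Lemma 5.3 with cycles as $\Gamma_A$, paths as $\Gamma_B$, $w_A(S)=\mathbf 1[S\subseteq F_A]$ and $w_B=\hat g^{\,2}$. If Bob never speaks, then $\hat g(V)=0$ for $V\ne\emptyset$, so only empty $\Gamma_B$ is needed.

A path has at most $k^2$ possible types, given by its first layer and its length. Summing over ordered lists of types, the expectation of the double sum in (7) is at most
$$5\sum_{z\ge0}\frac{(uq^t)^z}{z!}\;\sum_{j\ge0}\frac1{j!}\Big(\sum_{\text{types }J}\frac au\,\kappa^{c(J)}\cdot u\,q^{c(J)}\Big)^j.$$
By (3), $uq^t\le a$ and $\kappa q\le12k\varepsilon\le k^{-2}$. So this is at most $5e^{2a}$, which proves the claim. ∎

## 6 The Exposure Lemma (Lemma 5.3)

### 6.1 The Refined Protocol

Append $k$ sweeps to the schedule. In each sweep, every player takes a turn with an empty message. The number of turns is now $R\le2k^2$.

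To *expose* an edge is to write it on the blackboard. In each turn, the speaker does the following.

1. It exposes all its edges that share a vertex with a previously exposed edge.
2. It sends its message from the original protocol.
3. If this is the last original turn of Alice or of Bob, it samples and exposes a set $S$ of its unexposed edges. Let $w$ be its weight function and $F$ the set of edges exposed so far. Each $S$ with $|S|\le L$ receives probability $\frac{|S|!}{2\Lambda^{|S|}}\max_{S_0\subseteq F}w(S\cup S_0)$, and any remaining probability goes to $\emptyset$. Lightness makes this possible.
4. It applies Lemma A.1 to its current set of possible inputs, announces its part, and exposes the edges attached to that part.

The original messages and the weights are unchanged.

Call a copy $\phi$ *caught* if Alice's sample is exactly the part of $\phi_A$ still unexposed at that moment, and likewise for Bob and $\phi_B$. Let $d_A$ and $d_B$ be the sample sizes, with $d_B=0$ if Bob has no original turn. Averaging first over Alice's sample and then over Bob's gives
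$$\mathbb E\sum_\phi w_A(\phi_A)\,w_B(\phi_B)\le4\;\mathbb E\sum_{\phi\text{ caught}}\frac{\Lambda^{d_A+d_B}}{d_A!\,d_B!}.\tag{8}$$

From now on, fix the sampling coins, so that the refined protocol is deterministic. Given the blackboard between two turns, the inputs are independent. Each is uniform on a set that is spread outside its owner's exposed edges.

**Claim 6.1.** *With probability at least $1-6k^22^{-\Lambda}$, at most $K:=60k^4\Lambda$ edges are exposed.*

*Proof.* Track the sum of the players' deficiencies, which starts at zero and is never negative. Each of the following bounds fails with probability at most $2^{-\Lambda}$ in a given turn.

- **Step 1** raises the deficiency by at most $\Lambda$. Its outcomes $F'$ are disjoint events in $[F]$, and the increase is $\log(\Pr_{[F]}[F']/\Pr_{\mathcal A}[F'])$, where $\mathcal A$ is the speaker's current set.
- **Steps 2 and 3** raise it by at most $2\Lambda$. They have at most $2^Cu^{3L}\le2^\Lambda$ outcomes, and the increase is at most $\log(1/\Pr[\text{outcome}])$.
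- **Step 4** raises it by at most $\Lambda$ minus the number of edges it exposes, by Lemma A.1.

If no bound fails, step 4 exposes at most $4R\Lambda$ edges overall, and step 3 exposes at most $2L\le\Lambda$. Only these steps create new components of the exposed graph. Step 1 adds at most two edges per component per turn. The total is at most $5R\Lambda(1+2R)\le K$. ∎

There are at most $u^L$ copies, and each term in (8) is at most $u^L$. So runs that expose more than $K$ edges contribute at most
$$24k^2u^{2L}2^{-\Lambda}\le u^{-L}\le q^{\mathrm{cost}(\Gamma)}.\tag{9}$$

### 6.2 Counting Histories

Fix a caught copy. Call an edge of $\Gamma$ a *seed* if its image is exposed before the image of any adjacent edge of $\Gamma$. By (S1), adjacent edges are never exposed in the same turn. Every other edge is exposed in step 1, at the first turn of its owner after a neighbour is exposed. Sampled edges are seeds, since step 1 did not expose them.

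The *history* of the copy lists the seeds, the turn of each, and which of them were sampled. It determines $d_A$, $d_B$ and the turn at which every edge is exposed. There are at most $(4k^3)^s$ ways to specify $s$ seeds in one component.

Repeatedly passing from an exposed edge to an earlier exposed neighbour leads to a seed. Since the copy is caught, $\phi_A$ is exposed by Alice's last original turn, and $\phi_B$ by Bob's. By (S3), **each component has at least as many seeds as its cost**. In particular it has a seed, so the appended sweeps expose all of it.

Now fix a history with $s$ seeds, and let $\Gamma_i$ be the part of $\Gamma$ that it exposes by turn $i$. Call an edge of turn $i$ a *join* if both its endpoints lie in $\Gamma_{i-1}$. The number of vertices minus the number of edges rises by one at a seed, falls by one at a join, and is otherwise unchanged. It ends at $\pi$, so there are $s-\pi$ joins.

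Let $N_i$ count the copies of $\Gamma_i$ in the exposed graph that follow the history through turn $i$. This includes the requirement that the sampled seeds map onto the whole sample. Set $N_i=0$ if more than $K$ edges have been exposed. Then $N_0=1$, and $N_i$ is determined by the blackboard after turn $i$.

Suppose turn $i$ has $j$ joins, $d$ sampled seeds and $s'$ other seeds. Consider a copy counted by $N_{i-1}$.

- It extends only if $j$ specified, still unexposed edges of the speaker are present. By (2), this has conditional probability at most $(4/u)^j$.
- An extension is determined by the images of the new seeds, because every other new edge is attached to $\Gamma_{i-1}$. There are at most $d!\,K^{s'}$ choices for these images.

Thus $\mathbb EN_i\le(4/u)^j\,d!\,K^{s'}\,\mathbb EN_{i-1}$. Multiplying over all turns and using $\Lambda\le K$, we get
$$\frac{\Lambda^{d_A+d_B}}{d_A!\,d_B!}\;\mathbb EN_R\le K^s(4/u)^{s-\pi}\le u^\pi(4K/u)^s.$$

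Finally, $4k^3\cdot4K/u\le q/2$. Summing over histories, the runs with at most $K$ exposed edges contribute to (8) at most
$$4u^\pi\prod_{\text{components }J}\;\sum_{s\ge\mathrm{cost}(J)}(q/2)^s\le4\,u^\pi q^{\mathrm{cost}(\Gamma)}.$$
Adding (9) proves Lemma 5.3. ∎

## 7 Graph Streaming Bounds

### 7.1 The Lower Bound in Result 2

We may assume $t\ge2$. It suffices to treat $k=2pt$, since subdividing the edges of one layer gives every larger $k$ with the same $m$.

Define the *height* of an integer as its distance to the nearest multiple of $2p$. Integers of height $p$ are *peaks*. For $0\le j\le p$, player $j$ owns the layers of height $j$. Let Alice be player $0$ and Bob be player $1$, so that $\ell=t$.

Stream the edges in order of increasing height. The players speak in the order $0,1,\dots,p$ for $p-1$ passes, each writing the algorithm's memory. Alice then speaks once more, and the referee finishes the last pass. An algorithm with space $S$ gives a protocol with $p^2$ turns and cost $p^2S$. Conditions (S1) and (S2) hold.

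We check (S3) with $\rho=1$. A step to a lower height requires a later pass. So a sequence of integers that contains a peak cannot go on to reach height $0$ before pass $p+1$, or height $1$ before pass $p$.

Any two integers in layers $L_A$ have a peak between them. If both were reachable from $i$, the route to one of them would contain that peak, which is impossible within $p$ passes. If $p\ge2$, the same argument applies to $L_B$, because Bob last speaks in pass $p-1$. If $p=1$, Bob never speaks.

So this is a $t$-schedule, and Theorem 1 applies as in Section 3.4. ∎

### 7.2 The Upper Bound in Result 2

From a vertex $v$, *grow* a path by storing any arriving edge that extends it, up to $k$ edges in each direction.

**Lemma 7.1.** *Let $t\ge1$ and $k<2p(t+1)$. For every arrival order of a $k$-cycle, there are at most $t$ vertices whose paths cover the cycle after $p$ passes.*

*Proof.* Orient the cycle and unroll it onto the integers with period $k$. A vertex is *rising* if its outgoing edge arrives after its incoming edge, and *falling* otherwise. Both kinds occur. Let $\alpha(v)$ be the $p$-th rising vertex strictly after $v$, and let $\delta(v)$ be the $p$-th falling vertex strictly after $v$.

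Forward growth needs a new pass only at a falling vertex. Backward growth needs one only at a rising vertex. So if $v<v'\le\min\{\alpha\delta(v),v+k\}$, the paths from $v$ and $v'$ cover all edges between them. It therefore suffices to find $v$ with $(\alpha\delta)^t(v)\ge v+k$.

Let $n_\alpha$ and $n_\delta$ count the rising and falling vertices in one period. Reversing the orientation if necessary, assume $n_\delta\le n_\alpha$. Then $j:=n_\delta-pt<p$. We claim that some falling vertex $z$ has at least $j$ falling vertices in the interval $(z,\alpha(z))$.

This is trivial if $j\le0$. Otherwise,
$$j\,n_\alpha<j\,(pt+2p-j)\le p\,(pt+j)=p\,n_\delta,$$
where the second inequality is $(p-j)(pt-j)\ge0$. The $n_\alpha$ intervals $(v,\alpha(v))$ with $v$ rising cover each falling vertex $p$ times, modulo $k$. So one of them contains more than $j$ falling vertices, and we take $z$ to be the first.

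Each application of $\delta$ passes $p$ further falling vertices. Hence $(z,(\delta\alpha)^t(z)]$ contains at least $j+pt=n_\delta$ of them, which gives $(\delta\alpha)^t(z)\ge z+k$. Now take $v=\alpha(z)$. ∎

The algorithm samples each vertex with probability $\theta=\min\{1,(3/m)^{1/t}\}$, giving up if it samples more than $20\theta n$. It grows a path from each sample and reports whether the stored edges contain a $k$-cycle.

If the graph is a union of $k$-cycles, then by Lemma 7.1 each is covered with probability at least $\theta^t$, independently. So the error is at most $e^{-3}+1/20$. The space is $O(\theta nk\log n)=O(k^2n^{1-1/t}\log n)$. This completes the proof of Result 2. ∎

### 7.3 Estimation and Property Testing

The standard reductions, as in [AKSY20, AN21], now give explicit exponents.

**Corollary 7.2.** *Fix $\epsilon>0$, let $k$ be the largest odd integer below $1/\epsilon$, and suppose $k\ge4p$. On graphs of maximum degree two, each of the following requires $\Omega_\epsilon(n^{1-1/\lfloor k/2p\rfloor})$ space in $p$ passes, for $n$ an odd multiple of $k$:*

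- *$\epsilon$-testing connectivity or cycle-freeness, where being $\epsilon$-far means needing $\epsilon n$ edge changes;*
- *$(1+\epsilon)$-approximating the maximum matching size, the maximum cut, or the maximum acyclic subgraph.*

*Proof.* A union of $m$ cycles needs $m-1$ new edges to become connected, and $m-1\ge\epsilon n$ for large $n$. After one edge is deleted, it still has $m-1$ disjoint cycles, while a Hamiltonian cycle has none.

Since $k$ and $n$ are odd, the maximum cut is $n-1$ in one case and $n-m$ in the other. The maximum matching sizes are half of these values. With edges directed along the layers, the maximum acyclic subgraph also has size $n-1$ or $n-m$. The ratio tends to $k/(k-1)>1+\epsilon$. ∎

For MAX-CUT on general graphs, [FMW26] gives stronger bounds. The corollary concerns graphs of degree two.

## Appendix A: Tools

We use the following standard facts about $S_m$ [JK81].

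- Its irreducible representations are real orthogonal, and their matrix entries and characters satisfy the Schur orthogonality relations.
- The degree $d_\lambda$ counts standard tableaux and is given by the hook length formula. Also $\chi_{\lambda'}=\mathrm{sgn}\cdot\chi_\lambda$.
- Each $\chi_\lambda$ is a linear combination of permutation characters $\xi_\mu$ with $\mu_1\ge\lambda_1$.
- For $m\ge5$, every irreducible character other than the trivial and sign characters has degree at least $m-1$.

We also use hypercontractivity [OD14, Chapter 9]. On the uniform Boolean cube, for $s\ge2$,
$$\Big\|\sum_Sc_S\chi_S\Big\|_s^2\le\sum_S(s-1)^{|S|}c_S^2.\tag{10}$$

**Lemma A.1 (Density-restoring partition, after [GPW17]).** *Let $\mathcal A\subseteq[F]$ have deficiency $D$. It can be partitioned into sets $\mathcal A_j\subseteq[F\cup F_j]$, with $F_j$ disjoint from $F$, such that each $\mathcal A_j$ is spread outside $F\cup F_j$. For every $z>0$, a uniform element of $\mathcal A$ lies, except with probability $2^{-z}$, in a part whose deficiency in $[F\cup F_j]$ is at most $D+z-|F_j|$.*

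*Proof.* Let $\mathcal R$ be the set not yet assigned. Choose a maximal $F_j$ with $\Pr_{\mathcal R}[F_j]\ge2^{|F_j|}\Pr_{[F]}[F_j]>0$; the empty set qualifies. Put $\mathcal A_j=\mathcal R\cap[F\cup F_j]$. Maximality gives spreadness, and the deficiency of $\mathcal A_j$ is at most $D-|F_j|+\log(|\mathcal A|/|\mathcal R|)$. The parts chosen after $|\mathcal R|$ drops below $2^{-z}|\mathcal A|$ have total probability at most $2^{-z}$. ∎

**Lemma A.2.** *Let $\mathcal X\subseteq\{0,1\}^N$ have density at least $2^{-D}$, with $D\ge L$, and let $\hat f(S)=\mathbb E_{\mathcal X}\chi_S$. Then $\hat f^{\,2}$ is $(8D,L)$-light.*

*Proof.* This is a variant of the inequality of [KKL88]. Fix $F$ and $1\le d\le L$. For each $d$-set $S$ disjoint from $F$, choose $S'=S\cup S_0$ with $S_0\subseteq F$ maximizing $\hat f(S')^2$. Let $\Sigma=\sum_S\hat f(S')^2$ and $Q=\sum_S\hat f(S')\chi_{S'}$.

For every fixing of the coordinates in $F$, the polynomial $Q$ has degree at most $d$ and squared norm $\Sigma$. So (10) gives
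$$\Sigma=\mathbb E_{\mathcal X}Q\le2^{D/s}\|Q\|_s\le2^{D/s}(s-1)^{d/2}\sqrt\Sigma.$$
Taking $s=1+D/d$ yields $\Sigma\le(4D/d)^d$. Thus level $d$ contributes at most $2^{-d}$ to the sum in Definition 5.2, and level $0$ contributes at most $1$. ∎

**Lemma A.3 (One more bit).** *Let $(\zeta_J)$ be finitely many $\pm1$-valued random variables with any joint distribution, and let $h$ be a random variable with $|h|\le1$. Let $\theta_J\in(0,1]$, and write $\zeta_S$ and $\theta_S$ for products over $J\in S$. Then for every $s$,*
$$\sum_{|S|\le s}3^{-|S|}\theta_S\,\mathbb E[h\zeta_S]^2\le\sum_{|V|\le2s}\theta_V\,\mathbb E[\zeta_V]^2.$$

*Proof.* Call the two sides $A$ and $B$. Put $c_S=3^{-|S|}\theta_S\,\mathbb E[h\zeta_S]$ for $|S|\le s$. Then $A=\mathbb E[h\sum_Sc_S\zeta_S]$, so
$$A^2\le\sum_{S,S'}|c_S|\,|c_{S'}|\,\big|\mathbb E\,\zeta_{S\triangle S'}\big|.$$
Let $H$ be the polynomial on the uniform cube with coefficients $|c_S|/\sqrt{\theta_S}$. Since $\theta_S\theta_{S'}\le\theta_{S\triangle S'}$, Cauchy–Schwarz and Parseval's identity give
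$$A^2\le\sum_{|V|\le2s}\widehat{H^2}(V)\sqrt{\theta_V}\,|\mathbb E\,\zeta_V|\le\|H\|_4^2\sqrt B.$$
By (10), $\|H\|_4^2\le\sum_S3^{|S|}c_S^2/\theta_S=A$. Hence $A\le\sqrt B\le B$, because the term $V=\emptyset$ shows that $B\ge1$. ∎

**Lemma A.4.** *If $C\le m/8$ and $\lambda_1,\lambda_1'<m-C$, then $d_\lambda\ge(m/8C)^C$.*

*Proof.* Assume $\lambda_1\ge\lambda_1'$.

If $\lambda_1\ge m/8$, take a subdiagram consisting of the first row and $C$ further cells. Put $1,\dots,C$ at the start of the first row. Any $C$ of the remaining $\lambda_1$ numbers can then fill the lower cells. So $d_\lambda\ge\binom{\lambda_1}{C}\ge(m/8C)^C$.

Otherwise every hook is shorter than $m/4$, and $d_\lambda\ge m!/(m/4)^m\ge(4/e)^m\ge e^{m/8e}\ge(m/8C)^C$. ∎
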